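# Arnold diffusion in Arnold's example with a polynomially small coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold's 1964 example of instability has two parameters ε and μ, and the known proofs of diffusion need μ exponentially small in ε. We remove this hypothesis. For every nonzero μ smaller than a fixed power of ε, any two of Arnold's tori in an arbitrarily long range of actions are joined by a heteroclinic orbit. The perturbation is Arnold's own. No parameter values are excluded, and no genericity or arithmetic condition is assumed.

## 1. Introduction

Arnold's example [1] is

$$H=\tfrac12(I_1^2+I_2^2)+\varepsilon(\cos\varphi_1-1)\bigl(1+\mu(\sin\varphi_2+\cos t)\bigr).\tag{1}$$

For each ω, the torus $\{\varphi_1=I_1=0,\ I_2=\omega\}$ is invariant.

**Theorem 1.** *There is an absolute constant $P$ with the following property. Let $0<\varepsilon\le1$, $R\ge2$ and*

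$$0<|\mu|\le(\varepsilon/R)^P.$$

*Then for all $\omega,\omega'\in[-R,R]$, system (1) has an orbit asymptotic to the torus $I_2=\omega$ as $t\to-\infty$ and to the torus $I_2=\omega'$ as $t\to+\infty$. The orbit can be required to visit, in a given order, given neighbourhoods of finitely many other tori in this range.*

For example, if $\mu=\varepsilon^{2P}$, then for every $0<\varepsilon\le1/2$ there is an orbit along which $I_2$ goes from $-1/\varepsilon$ to $1/\varepsilon$.

### Previous results

Arnold [1] and Bessi [7] obtained diffusion in (1) for $0<\mu<e^{-C/\sqrt\varepsilon}$; see the surveys [3, 4]. Diffusion without exponential smallness is stated as an open question by Baldomá, M-Seara and Moreno [2, §2.3.2], and it motivates their study of degenerate splitting. The difficulty is that for $\mu$ a power of ε, the Melnikov function no longer describes the splitting. Harmonics of high order in μ can dominate, depending on the arithmetic of ω.

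For μ a power of ε, there are upper bounds on the splitting, and lower bounds for individual tori under conditions on the frequency and the perturbation [10, 11, 16, 19]. Simó and Valls [20] studied the golden torus of (1) formally and numerically. More is known for isochronous models with only one fast frequency [6, 13]. The general diffusion theorems for nearly integrable systems [5, 8, 14, 17] concern generic perturbations in differentiable classes, and do not decide the question for a given analytic system.

We do not compute $P$. The cases $\mu=\varepsilon$ and μ independent of ε are not covered. We make no claim about transversality or diffusion times.

### Method

We never bound the real splitting from below. Suppose instead that some torus cannot be crossed. Then its multi-bump homoclinic orbits come in curves (§4). Two-bump orbits force the existence of an invariant hypersurface, to very high order (§5). Three-bump orbits then force a directional derivative of a splitting function to vanish to order at least about $1/\varepsilon$ at a real point (§6).

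By the Schwarz lemma, that derivative is tiny even near the complex singularity of the separatrix. There, first-order perturbation theory is valid and shows that it is not tiny (§3).

The multi-bump functional comes from Bessi [7], as presented in [3]. The use of complex singularities goes back to Lazutkin [15]. The principle that absence of drift forces invariant objects goes back to Birkhoff; see [12] for its use in Arnold diffusion.

## 2. Action functionals and barriers

In §§2–3, constants $C,c$ and implied constants are absolute.

Put $\kappa=\varepsilon^{-1/2}$, $x=\varphi_1$, $y=\kappa I_1$, $I=\kappa I_2$ and $\theta=(\varphi,\tau)=(\varphi_2-\pi/2,\,t)$. In the time $s=t/\kappa$, the system becomes

$$H=\tfrac12(y^2+I^2)-V(x)(1+\mu f(\theta)),\qquad\dot\tau=\kappa,$$

where $V=1-\cos x$ and $f=\cos\varphi+\cos\tau$. We lift θ to $\mathbb R^2$; "periodic" means $2\pi\mathbb Z^2$-periodic. For $a\in\mathbb R$ set

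$$\mathcal T_a=\{x=y=0,\ I=a\},\quad \nu=(a,\kappa),\quad \Omega=2+|a|+\kappa,\quad \psi(\theta)=\varphi-a\tau/\kappa.$$

The unperturbed separatrix is $x_0(s)=4\arctan e^s$. On the section $\Pi=\{x\equiv\pi,\ y>0\}$ we use the canonical coordinates $(\theta,A)$, where $A=(I,-H/\kappa)$.

**Lemma 2.1.** *There are $\mu_0,T_0>0$ such that the following holds for $|\mu|\le\mu_0$, $\kappa\ge1$ and $a\in\mathbb R$.*

*(i) The stable and unstable manifolds of $\mathcal T_a$ first meet Π in the graphs of $dS^s_a$ and $dS^u_a$, where*

$$S^s_a=c_a\cdot\theta-U_a(\theta),\qquad S^u_a=c_a\cdot\theta+U_a(-\theta),\qquad c_a=(a,-a^2/2\kappa).$$

*The function $U_a$ is periodic. It is holomorphic and $O(1)$ for $|\operatorname{Im}\theta|\le1$ and complex $|\mu|\le\mu_0$.*

*(ii) Let $\psi^s(\theta)$ and $\psi^u(\theta)$ be the limits of ψ along the stable and unstable half-orbits through θ. Then $\psi^s-\psi$ is analytic and periodic, and $\psi^u(\theta)=-\psi^s(-\theta)$. Moreover $S^s_{a+\delta}=S^s_a+\delta\psi^s+o(\delta)$ in $C^1$ on compact sets.*

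*(iii) If $\theta'-\theta=T(b,\kappa)$ with $T>T_0$, there is an orbit segment, called a passage, from $x=-\pi$ at phase θ to $x=\pi$ at phase $\theta'$. Its action $\mathcal A(\theta,\theta')$ is analytic, and its end momenta are $-\partial_\theta\mathcal A$ and $\partial_{\theta'}\mathcal A$. With $E(s)=e^{-s}+e^{s-T}$, it satisfies*

$$|x|+|y|\le CE^{1/2},\qquad |I-b|\le C(E+1/T).$$

*As $T\to\infty$, uniformly in θ and in bounded $b$, its two ends approach the stable and unstable half-orbits of $\mathcal T_b$ through θ and $\theta'$, and*

$$\mathcal A(\theta,\theta')=\tfrac12b^2T+U_b(\theta)+U_b(-\theta')+o(1).\tag{2}$$

*Proof.* We treat $T\le\infty$ together, taking $b=a$ if $T=\infty$. Let $x_T(s)=x_0(s-T)-x_0(-s)$. Seek a solution

$$x=x_T+v,\qquad \theta(s)=(\varphi+bs+w,\ \tau+\kappa s),$$

with $x(0)=-\pi$, $x(T)=\pi$ and $w(0)=w(T)=0$. If $T=\infty$, drop the conditions at $T$. Use the norm $\sup(|v|E^{-1/2}+|w|)$. The equations are

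$$\ddot v-v\cos x_T=(1+\mu f)\sin x-v\cos x_T-\ddot x_T,\qquad \ddot w=\mu V(x)f_\varphi.$$

We have $\ddot x_T-\sin x_T=O(e^{-T}E)$, and the boundary values of $v$ are $O(e^{-T})$.

The function $\beta(s)=e^{-s/2}(\frac12+\tanh s)$ satisfies $-\ddot\beta+\beta\cos x_0=\frac34\beta$. For large $T$, the function $\beta_T=\beta(s)+\beta(T-s)$ therefore satisfies $-\ddot\beta_T+\beta_T\cos x_T\ge\frac12\beta_T$. It is comparable to $E^{1/2}$. By the maximum principle, the linear operator acting on $v$ has a uniformly bounded inverse. The Green function for $w$ is bounded by $\min(s',T-s')$, where $s'$ is the integration variable, and $V(x)=O(E)$.

The problem is thus a contraction on a ball of small absolute radius, also for complex θ and μ. This gives existence, uniqueness in that ball, and the stated bounds. For finite $T$, analyticity in the endpoints follows from the implicit function theorem. Convergence as $T\to\infty$ follows from compactness and uniqueness.

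For $T=\infty$, define

$$U_a(\theta)=\int_0^\infty\Bigl(\tfrac12\dot x^2+\tfrac12\dot w^2+V(x)(1+\mu f)\Bigr)ds.$$

The first variation formula gives the momenta, and dominated convergence gives (2). The statements about unstable orbits follow from the reversing symmetry $(x,\theta,s)\mapsto(-x,-\theta,-s)$.

The same contraction with decay exponent $3/4$ gives $|x|\le Ce^{-3s/4}$. This absorbs the factor $s$ produced by varying $a$, so $(v,w)$ is Lipschitz in $a$ in the original norm. By stationarity of the action,

$$\partial_aU_a=\int_0^\infty s\,\mu Vf_\varphi\,ds=\int_0^\infty s\ddot w\,ds=-w(\infty).$$

Since $\psi^s=\psi+w(\infty)$, this proves (ii). Cauchy's estimate gives the $C^1$ statement. ∎

Define the $k$-bump functional

$$F^k_{a,b}(\theta_1,\dots,\theta_k)=S^u_a(\theta_1)+\sum_{i<k}\mathcal A(\theta_i,\theta_{i+1})-S^s_b(\theta_k).$$

Its critical points are orbits from $\mathcal T_a$ to $\mathcal T_b$. Write $a\sim b$ if, for some $k$, the negative gradient flow of $F^k_{a,b}$ has an isolating neighbourhood whose homological Conley index over $\mathbb Z/2$ is nonzero.

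We use three standard properties of this index [9]. A nonzero index implies a nonempty invariant set. Isolating neighbourhoods and their indices persist under small perturbations of the vector field. The index of a product flow is the tensor product of the indices.

A *well* of a function $F$ is a bounded open set $O$ with $\min_{\bar O}F<\min_{\partial O}F$.

**Lemma 2.2.** *The relation ∼ is open, symmetric and transitive. If $a\sim b$, there is an orbit from $\mathcal T_a$ to $\mathcal T_b$. If $F^k_{a,b}$ or $-F^k_{a,b}$ has a well, then $a\sim b$.*

*Proof.* Openness follows from persistence, and symmetry from the reversing symmetry. A nonempty compact invariant set of a gradient flow contains a critical point. A well contains a compact regular sublevel set. Its index is nonzero in degree 0 for a well of $F$, and in top degree for a well of $-F$.

For transitivity, take $n=(n_1,n_2)\in\mathbb Z^2$ with $n_2\to\infty$ and $\kappa n_1/n_2\to b$. By Lemma 2.1(iii), the gradient of

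$$F^{k+l}_{a,c}(\theta_1,\dots,\theta_k,\ \theta'_1+2\pi n,\dots,\theta'_l+2\pi n)$$

converges on compact sets to $(\nabla F^k_{a,b},\nabla F^l_{b,c})$. Apply the product formula and persistence. ∎

The orbits obtained in this last step pass arbitrarily close to $\mathcal T_b$.

Call $a$ a *barrier* if there is no $b$ with $a\sim b$. If $a$ is not a barrier, all points of some neighbourhood of $a$ are related to each other. Hence all points of an interval without barriers are related. For $|a|\le\kappa R$ we have $\Omega\le(R/\varepsilon)^3$. So Theorem 1 follows, with $P=3P_0$, from the next statement.

**Theorem 2.** *There is an absolute constant $P_0$ such that $a$ is not a barrier if $0<|\mu|\le\Omega^{-P_0}$.*

The symmetries $\varphi\mapsto-\varphi$ and $\theta\mapsto\theta+(\pi,\pi)$ let us assume $a\ge0$ and $\mu>0$. Put

$$L=S^u_a-S^s_a,\qquad M=\{L=\min L\}\subset\mathbb R^2.$$

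The function $L$ is even, periodic and analytic. Expanding the action in μ gives

$$L=\text{const}+\mu L_1+O(\mu^2),\qquad L_1=B(a)\cos\varphi+B(\kappa)\cos\tau,\tag{3}$$

where

$$B(k)=\int_{\mathbb R}V(x_0(s))\cos ks\,ds=\frac{2\pi k}{\sinh(\pi k/2)}.$$

If Ω is at most a given constant $\Omega_0$ and $P_0$ is large, (3) shows that $(0,2\pi)^2$ is a well of $L$. We may therefore assume $\Omega\ge\Omega_0$. We choose first $\Omega_0$ and then $P_0$ sufficiently large.

Two ranges of $a$ need extra information:

$$\text{(E1)}\quad 0\le a\le1,\qquad\qquad\text{(E2)}\quad|a-\kappa|\le1/\Omega.$$

In both, $\kappa\ge\Omega/3$.

**Lemma 2.3.** *Let $(\varphi,\tau)\in M$. In case (E1), $\cos\varphi\le-\frac12$. In case (E2), $\cos(\varphi-\tau)\ge\frac12$.*

*Proof.* We compare with the point $(\pi,\pi)$, which minimises $L_1$. In case (E1), (3) gives $\mu B(1)(1+\cos\varphi)\le C\mu^2$, which suffices.

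In case (E2) we need the second derivative

$$\partial_\mu^2L|_{\mu=0}=\int_{\mathbb R}\bigl(v_1f\sin x_0+w_1V(x_0)f_\varphi\bigr)ds.$$

Here $f$ is evaluated at $\theta+\nu s$. On each half-line, $v_1$ and $w_1$ are the bounded solutions of

$$\ddot v_1-v_1\cos x_0=f\sin x_0,\qquad\ddot w_1=V(x_0)f_\varphi,\qquad v_1(0)=w_1(0)=0.$$

For the forcing $e^{iks}\sin x_0$, choose $h_1,h_2$ successively so that $e^{iks}(-k^{-2}\sin x_0+k^{-3}h_1+k^{-4}h_2)$ solves the first equation up to $O(|k|^{-3}e^{-|s|})$. Its value at $0$ is $O(|k|^{-3})$, since $\sin x_0(0)=0$. The maximum principle gives

$$v_1=-\kappa^{-2}f\sin x_0+O(\kappa^{-3}e^{-|s|/2}).$$

Integration by parts gives $\int w_1Vf_\varphi=-\int\dot w_1^2$ and $\dot w_1=a^{-1}V(x_0)\cos(\varphi+as)+O(\kappa^{-2}e^{-|s|})$. Integrating out the rapidly oscillating terms,

$$\partial^2_\mu L|_{\mu=0}=-\kappa^{-2}\Bigl[(1+\cos(\varphi-\tau))\int\sin^2x_0+\tfrac12\int V(x_0)^2\Bigr]+O(\kappa^{-3}).$$

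Thus on $M$,

$$0\ge L-L(\pi,\pi)\ge c\mu^2\kappa^{-2}\bigl(1-\cos(\varphi-\tau)-C/\kappa\bigr)-C\mu^3.$$

The claim follows because $1/\kappa$ and $\mu\kappa^2$ are small. ∎

## 3. A splitting function that cannot be too flat

### 3.1 A normal form without small divisors

By Moser's theorem [18], there are analytic canonical coordinates $(\xi,\zeta)$ near the saddle in which the pendulum Hamiltonian is $h(p)=p+O(p^2)$, with $p=\xi\zeta$. We take them tangent to $((y+x)/\sqrt2,(y-x)/\sqrt2)$. Put $J=I-a$, and fix

$$N=\lceil\Omega^2\rceil.$$

**Lemma 3.1.** *Let $\rho=cN^{-3}$ and let $r_1$ be a small absolute constant. For complex $|\mu|\le\Omega^{-C}$ there is a periodic canonical change of variables, preserving τ and defined on*

$$|\xi|,|\zeta|<r_1,\qquad|p|,|J|<\rho,\qquad|\operatorname{Im}\theta|<\tfrac12,$$

*after which the Hamiltonian is*

$$H=aJ+\tfrac12J^2+p\,\lambda(\theta,J,p)+\mathcal R,\qquad\mathcal R\in(J,p)^N.\tag{4}$$

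*Here $(J,p)^N$ is the $N$-th power of the ideal generated by $J$ and $p$. The change is holomorphic in all variables and in μ, and is real for real μ. It differs from the identity by $O(|\mu|\Omega^C)$ and equals the identity on $\xi=\zeta=0$. Also $\lambda_0(\theta):=\lambda(\theta,0,0)=1+O(|\mu|\Omega^C)$.*

*Proof.* Write $H=aJ+\frac12J^2+h(p)+W$, initially with $W=-\mu Vf$. We work in extended phase space, so that brackets with $H$ include $\kappa\partial_\tau$. The perturbation $W$ and all generating Hamiltonians will be at least quadratic in $(\xi,\zeta)$. Brackets preserve this property.

Give the monomial $e^{ik\cdot\theta}\xi^\alpha\zeta^\beta J^l$ the *weight* $\alpha-\beta$ and the *degree* $\min(\alpha,\beta)+l$. Let $\mathcal P$ be the projection onto monomials of nonzero weight and degree less than $N$. We must achieve $\mathcal PW=0$.

For $\frac12\le\eta\le1$, define the norm of a series as the sum of the suprema of its terms on

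$$|\xi|,|\zeta|\le e^\eta r_1,\qquad|p|,|J|\le e^\eta\rho,\qquad|\operatorname{Im}\theta|\le\eta.$$

This norm is submultiplicative. When η decreases by δ, the operators $\partial_\theta$ and $\xi\partial_\xi-\zeta\partial_\zeta$ cost a factor $C/\delta$. The other first derivatives cost $C/(\rho\delta)$.

Suppose $W$ and its first derivatives have norm at most $\rho^2$. On the range of $\mathcal P$, consider $\mathcal L\chi=\mathcal P\{\chi,H-\mathcal PW\}$. The part of $W-\mathcal PW$ of degree at most one has the form $p\,b(\theta)$. Hence $\mathcal L=\mathcal L_0+\mathcal L_+$, where

$$\mathcal L_0=\nu\cdot\partial_\theta+(1+b)(\xi\partial_\xi-\zeta\partial_\zeta)-p\,b_\varphi\,\partial_J$$

preserves degree. The operator $\mathcal L_+$ strictly raises degree and has norm at most $C\rho/\delta$ with loss δ.

For $b=0$, the operator $\mathcal L_0$ is diagonal, with eigenvalues $ik\cdot\nu+\alpha-\beta$. Their modulus is at least $|\alpha-\beta|\ge1$. Since $\|b\|+N\|b_\varphi\|\le CN\rho$, we get $\|\mathcal L_0^{-1}\|\le2$. The Neumann series for $\mathcal L^{-1}$ stops after $N$ terms. Dividing the loss δ into $N$ equal parts gives

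$$\|\mathcal L^{-1}\|\le2N\max(1,C\rho N/\delta)^N.$$

At step $n\ge1$ take $\delta_n=c'n^{-2}$, and choose the constant in ρ so that $C\rho N/\delta_n\le(n/N)^2$. Then $\|\mathcal L^{-1}\|\le2Ne^{2n}$.

Set $\chi=\mathcal L^{-1}\mathcal PW$. Then

$$\{H,\chi\}=-\mathcal PW-(1-\mathcal P)\{\chi,H-\mathcal PW\}-\{\chi,\mathcal PW\}.$$

The projection $1-\mathcal P$ kills $\nu\cdot\partial_\theta\chi$, so the estimate of this expression does not involve ν.

Compose with the time-one map of χ, losing a further $C\delta_n$ in η. Let $\epsilon_n=\|\mathcal PW\|$ at step $n$. The Lie series gives

$$\epsilon_{n+1}\le N^CC^n\epsilon_n^2.$$

The changes in the coordinates, in $W$, and in their first derivatives are at most $N^CC^n\epsilon_n$. Since $\epsilon_1=O(|\mu|)$, the iteration converges for $|\mu|\le N^{-C}$, with a larger $C$, and preserves the inductive bound on $W$. ∎

In the new coordinates, the local unstable manifold is $\{\zeta=J=0\}$. On it $\dot\theta=\nu$ and $\dot\xi=\lambda_0\xi$. The local stable manifold is $\{\xi=J=0\}$. By the uniqueness in the proof of Lemma 2.1, these continue to the graphs described there.

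### 3.2 The splitting function

The unperturbed separatrix is $(\xi,\zeta)=(4\sqrt2\,e^s,0)$ near $s=-\infty$ and $(0,4\sqrt2\,e^{-s})$ near $s=+\infty$. Fix $r_0=4\sqrt2\,e^{-s_0}<r_1/20$.

Call $\{\xi=r_0\}$ the *exit section* and $\{\zeta=r_0\}$ the *entry section*. Both have coordinates $(\theta,J,p)$. Let $G$ be the Poincaré map from exit to entry along the separatrix, and put

$$g(\theta)=p\bigl(G(\theta,0,0)\bigr).$$

For a phase $z$ on Π, let $z^-$ be the exit phase of the unstable orbit through $z$. Let $z^+$ be the entry phase of the stable orbit through $z$. The maps $z\mapsto z^\pm$ are analytic diffeomorphisms commuting with lattice translations, and

$$z^\pm=z\pm s_0\nu+O(\mu\Omega^C),\qquad\psi^s(z)=\psi(z^+),\qquad\psi^u(z)=\psi(z^-).$$

Define $\Delta(u,\theta)$ as the value of $p$, after time $2s_0$, on the orbit starting at $(\xi,\zeta,J,\theta)=(r_0e^{-u},0,0,\theta)$.

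**Lemma 3.2.** *The function Δ is holomorphic for $|u|\le\frac\pi2-\frac1\Omega$ and $|\operatorname{Im}\theta|\le\frac14$. There $|\Delta|\le\mu\Omega^C$, and*

$$\Delta(u,\theta)=-\mu\,(\nu\cdot\nabla L_1)\bigl(\theta+(s_0+u)\nu\bigr)+O(\mu^2\Omega^C).$$

*Proof.* For $\mu=0$ the orbit is $x_0(s-s_0-u)$, $0\le s\le2s_0$. Its argument stays at distance at least $1/\Omega$ from $\pm i\pi/2$, so $\sin x_0$ and $\cos x_0$ are $O(\Omega^2)$. The variational equation has the solutions $\operatorname{sech}s$ and $\sinh s+s\operatorname{sech}s$. Its propagator is therefore $O(\Omega^4)$.

For a deviation $\delta x$, the remaining terms in the equations are $O(\Omega^2(|\delta x|^2+|\mu|))$. By variation of constants, for complex $|\mu|\le\Omega^{-C}$ the perturbed orbit stays within $|\mu|\Omega^{C'}$ of the unperturbed one. For $C$ large, it ends in the chart of Lemma 3.1. So Δ is holomorphic in μ on this disc, is bounded by 1, and vanishes at $\mu=0$. Cauchy's estimates give both bounds.

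It remains to compute the linear term, which we may do for real $u,\theta$. The pendulum energy has derivative $\mu f\,\frac d{ds}V(x)$. Compare the endpoint of our orbit with the point of the stable manifold having the same ζ and θ. To first order, their difference in $p$ is their difference in pendulum energy. This is

$$\mu\int_{\mathbb R}(V\circ x_0)'(s)\,f\bigl(\theta+(s_0+u+s)\nu\bigr)ds.$$

Integrate by parts. ∎

**Proposition 3.3.** *Let $z\in M$, and let $Y\in\mathbb R^2$ be a unit vector. In cases (E1) and (E2), assume that $Y$ makes an angle at most $1/10$ with the line $\mathbb R\nu$. Then the function*

$$u\mapsto Y\cdot\partial_\theta\Delta(u,z^-)$$

*does not vanish to order $N-1$ at $u=0$.*

*Proof.* Let $Q$ be this function divided by μ. Write $z^-+s_0\nu=(\hat\varphi,\hat\tau)$. By Lemma 3.2, $|Q|\le\Omega^C$ and $Q=Q_1+O(\mu\Omega^C)$, where

$$Q_1(u)=Y_1\,aB(a)\cos(\hat\varphi+au)+Y_2\,\kappa B(\kappa)\cos(\hat\tau+\kappa u).$$

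Suppose $Q=O(u^{N-1})$. The Schwarz lemma gives $|Q|\le\Omega^C(1-c/\Omega)^{N-1}$ on $|u|\le\frac\pi2-\frac2\Omega$. Writing $\|\cdot\|$ for the supremum on this disc, we obtain

$$\|Q_1\|\le\Omega^C(\mu+e^{-c\Omega}).\tag{5}$$

We now bound $\|Q_1\|$ from below. Let $u_*=-i(\frac\pi2-\frac3\Omega)$. For $0\le k\le\Omega$ we have $kB(k)e^{iku_*}\ge ck^2$. Apply the operators $(\partial_u^2+\kappa^2)(\partial_u+ia)$ and $(\partial_u^2+a^2)(\partial_u+i\kappa)$ to $Q_1$ at $u_*$. Cauchy's estimate gives

$$\bigl(|Y_1|a^3+|Y_2|\kappa^3\bigr)\,|a^2-\kappa^2|\le C\Omega^3\|Q_1\|.$$

Outside (E1) and (E2), this yields $\|Q_1\|\ge c\Omega^{-4}$. It does so in case (E1) as well, since there $|Y_2|\ge\frac12$.

In case (E2), $Y_1Y_2>0$, and $\cos(\hat\varphi-\hat\tau)\ge0$ by Lemma 2.3. The two growing exponentials in $Q_1(u_*)$ therefore cannot cancel, while the other two are exponentially small. Hence $|Q_1(u_*)|\ge c\kappa^2$.

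Each case contradicts (5) when $\Omega_0$ and $P_0$ are large. ∎

## 4. The geometry of a barrier

**From now on the parameters are fixed, and we assume that $a$ is a barrier.** Constants may depend on these parameters.

**Lemma 4.1.** *Every component Γ of $M$ is a piecewise analytic curve, invariant under translation by $2\pi m$ for some $m\in\mathbb Z^2$ with $\psi(m)\ne0$. Both $\psi^s$ and $\psi^u$ map Γ homeomorphically onto $\mathbb R$.*

*Proof.* First, $\psi^u$ is not constant on any arc of $M$. Otherwise the exit phases of that arc would contain a segment parallel to ν. For $z^-$ inside the segment, all initial points $(r_0e^{-u},0,0,z^-+t\nu)$ with small real $u,t$ would be homoclinic. Then $\nu\cdot\partial_\theta\Delta(\cdot,z^-)\equiv0$, contrary to Proposition 3.3. By symmetry, $\psi^s$ is not constant on any arc of $M$ either.

In particular, $M$ is a proper analytic subset of the plane. It is therefore a locally finite graph whose half-branches have analytic parametrisations. The function $\psi^s$ is strictly monotone on each sufficiently short half-branch.

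Next, $\psi^s|_M$ has no strict local extremum. Suppose $z$ is a strict local maximum, and let $O$ be a small disc about $z$. By Lemma 2.1(ii),

$$F^1_{a,a+\delta}=L-\delta\psi^s+o(\delta).$$

Near $M\cap\partial O$ we have $\psi^s\le\psi^s(z)-c$. On the rest of $\partial O$ we have $L\ge\min L+c$. So $O$ is a well for small $\delta>0$, which is impossible at a barrier. For a minimum, use $\delta<0$. Thus every point of $M$ has at least two half-branches.

Finally, $M$ contains no Jordan curve, since its interior would be a well of $-L$. So Γ is a tree, and it is the universal cover of a finite graph in $\mathbb T^2$. The fundamental group of that graph is free and embeds in $\mathbb Z^2$, so it has rank at most one. All vertices have degree at least two, so the graph is a circle.

Hence Γ is a periodic line on which $\psi^s$ is strictly monotone. Its increment over a period is $\psi(2\pi m)\ne0$. The statement for $\psi^u$ follows by applying this to $-\Gamma$. ∎

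Fix such a Γ. A *chain* is a tuple $(z_1,\dots,z_k)$, with $k=2$ or $3$, such that $z_i$ lies in a lattice translate $\Gamma_i$ of Γ and

$$\psi^s(z_i)=\psi^u(z_{i+1}).$$

Its *gaps* are $T_i^0=(\tau(z_{i+1})-\tau(z_i))/\kappa$.

**Lemma 4.2.** *Consider a sequence of chains whose gaps tend to $+\infty$. For all but finitely many of them, $F^k_{a,a}$ has a critical point $(\theta_1,\dots,\theta_k)$ with*

$$\psi^s(\theta_1)=\psi^s(z_1).$$

*Writing $\theta_{i+1}-\theta_i=T_i(b_i,\kappa)$, these points satisfy*

$$\operatorname{dist}(\theta_i,\Gamma_i)\to0,\qquad b_i\to a,\qquad T_i/T_i^0\to1.$$

*In particular $\theta_1-z_1\to0$.*

*Proof.* Let $\mathcal D$ be the set where $\operatorname{dist}(\theta_i,\Gamma_i)\le\delta$ and $|b_i-a|\le\delta$. Take δ so small that the closed δ-neighbourhood of Γ meets $M$ only in Γ. On $\mathcal D$,

$$T_i\det\bigl(m,(b_i,\kappa)\bigr)=T_i^0\det(m,\nu)+O(1),$$

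and $\det(m,\nu)=\kappa\psi(m)\ne0$. So for small δ, the time $T_i$ is comparable to $T_i^0$. The set $\mathcal D$ is compact modulo simultaneous translation by $2\pi m$, which preserves $F^k_{a,a}$.

By (2), with $b_0=b_k=a$,

$$F^k_{a,a}=\tfrac12\sum_{i<k}T_i(b_i-a)^2+\sum_{i\le k}\bigl(U_{b_{i-1}}(-\theta_i)+U_{b_i}(\theta_i)\bigr)+o(1).$$

At the chain itself $T_i(b_i-a)=O(1)$, so the value is $k\min L+o(1)$. At any minimiser on $\mathcal D$, we therefore have first $b_i\to a$ and then $L(\theta_i)\to\min L$. Thus all minimisers are eventually interior points and satisfy the stated limits.

A compact component of the set of minimisers would give a well. Since $a$ is a barrier, there is an unbounded component. On it, $\psi^s(\theta_1)$ covers a half-line. The set of values of $\psi^s(\theta_1)$ on minimisers is invariant under translation by $\psi(2\pi m)\mathbb Z$, so it is all of $\mathbb R$. ∎

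## 5. Two-bump orbits and invariant hypersurfaces

### 5.1 Passages in normal coordinates

Put $\sigma=|J|+|p|$. Write $O^*(\delta^\alpha)$ for $O(\delta^\alpha\log^C(1/\delta))$. By (4),

$$\begin{aligned}
\dot\theta&=\nu+(J+p\lambda_J,0)+O(\sigma^{N-1}), & \dot J&=-p\lambda_\varphi+O(\sigma^N),\\
\dot\xi&=(\lambda_0(\theta)+O(\sigma))\xi+O(\sigma^{N-1}), & \dot p&=O(\sigma^N).
\end{aligned}\tag{6}$$

Let $Z$ be the vector field in $(\theta,J,p)$ obtained by dropping the remainders.

Consider a sequence of passages with $T\to\infty$ and $b\to a$. By Lemma 2.1(iii), they stay in the chart between entry and exit, and $\sup\sigma\to0$ there. Let $\sigma_0$ be the value of σ at entry.

**Lemma 5.1.** *If $J=O(p)$ at entry, then $p>0$ and $T=O(\log(1/\sigma_0))$. Whenever $T=O(\log(1/\sigma_0))$, the following hold between entry and exit: $\sigma=O^*(\sigma_0)$; the function $\psi(\theta)$ varies by $O^*(\sigma_0)$; $p$ varies by $O^*(\sigma_0^N)$; and*

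$$p=r_0^2\exp\Bigl(-\int_{\rm entry}^{\rm exit}\lambda_0\,ds\Bigr)(1+o(1))+O^*(\sigma_0^{N-1}).\tag{7}$$

*Proof.* Over times $O(\log(1/\sigma_0))$, the first three bounds follow by integrating (6). With $p_0$ the entry value of $p$, variation of constants gives

$$\xi(s)=(1+o(1))\exp\Bigl(\int_0^s\lambda_0\Bigr)\bigl(p_0/r_0+O^*(\sigma_0^{N-1})\bigr).$$

This proves (7). If $J=O(p)$ at entry, then $p_0\ne0$, since the orbit is not on the stable manifold. The formula then shows that $|\xi|$ reaches $r_1$ within time $O(\log(1/\sigma_0))$, and that ξ has the sign of $p_0$. ∎

The same statements hold backwards from the exit.

### 5.2 Sheets and their saturations

Call a point $z$ of a translate of Γ *regular* if the following hold near it:

- the curve is analytic, with a defining function $r$;
- $L-\min L=r^{q+1}\cdot(\text{a nonvanishing analytic function})$, so that $q$ is odd;
- $d\psi^s$ and $d\psi^u$ do not vanish on the tangent to the curve.

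All but finitely many points per period are regular. Let $d$ be a common multiple of the finitely many values of $q$.

The entry and exit sections carry the symplectic form $\varpi=d(J\,d\varphi-H\,d\tau/\kappa)$, which $G$ preserves. At $J=p=0$,

$$\varpi=dJ\wedge d\psi-\lambda_0\,dp\wedge d\tau/\kappa.\tag{8}$$

For regular $z$, the *arriving sheet* is the germ of $G(\{J=p=0\})$ at $z^+$. The *departing sheet* is the germ of $G^{-1}(\{J=p=0\})$ at $z^-$. Each has analytic parameters $(t,r)$ in which

$$p=r^q,\qquad J=r^q\cdot(\text{analytic}),\qquad t\mapsto\theta(t,0)\ \text{is transverse to }\nu.\tag{9}$$

We check this for the arriving sheet. Both $(J,p)$, pulled back to Π, and $A-dS^s_a$ are defining functions for the stable manifold. They differ by an invertible analytic matrix. On the unstable graph, $A-dS^s_a=dL$. This is $r^q$ times a nonvanishing covector, which at $r=0$ is conormal to Γ.

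By (8), the normal vector $(\delta J,\delta p)$ corresponds to the covector $\delta J\,d\psi-\lambda_0\,\delta p\,d\tau/\kappa$. The conormal to Γ is not proportional to $d\psi^s$, so $\delta p\ne0$. Since $q$ is odd, we can rescale $r$ to obtain (9). The departing sheet is treated in the same way.

Now substitute $J=pj$ and $p=\varrho^q$. The field $Z$ becomes analytic in $(\theta,j,\varrho)$. At $\varrho=0$ it is $\dot\theta=\nu$, $\dot j=-\partial_\varphi\lambda_0$. By (9), the $Z$-orbits through a sheet form a graph $j=\Phi(\theta,\varrho)$. It is analytic near $\varrho=0$, over a strip around the line through $z^\pm$ in direction ν.

Write $\Phi^u_z$ for the function obtained from the arriving sheet, and $\Phi^s_z$ for the one from the departing sheet. Both solve

$$\bigl(\nu\cdot\partial_\theta+p(\Phi+\lambda_J)\partial_\varphi\bigr)\Phi=-\lambda_\varphi,$$

with the derivatives of λ evaluated at $(\theta,p\Phi,p)$. Expand $\Phi=\sum_\alpha\Phi_\alpha(\theta)p^\alpha$, with $\alpha\in\frac1d\mathbb Z_{\ge0}$. Then

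$$\nu\cdot\partial_\theta\Phi_\alpha=\text{a polynomial in }\Phi_\beta,\ \partial_\varphi\Phi_\beta\quad(\beta<\alpha).\tag{10}$$

The polynomial has periodic coefficients and is the same for all sheets. By induction, each $\Phi_\alpha$ and its derivatives grow at most polynomially with the distance from $z$ along the strip. These bounds and the strip widths are uniform when $z$ stays in a compact set of regular points modulo the lattice.

For such $z$, a passage entering on the arriving sheet satisfies, from entry to exit,

$$J/p=\sum_{\alpha<N-1}\Phi^u_{z,\alpha}(\theta)\,p^\alpha+O^*(p^{N-1}).\tag{11}$$

Indeed, let $\mathcal E$ be $J/p$ minus the sum. At entry, $\mathcal E=O(p^{N-1})$. Equations (6) and (10), with the polynomial growth, give $\dot{\mathcal E}=O^*(p)\mathcal E+O^*(p^{N-1})$. The time is $O(\log(1/p))$ by Lemma 5.1, so (11) follows. Integrating backwards gives (11) with $\Phi^s_z$ for a passage exiting on a departing sheet.

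### 5.3 The saturations agree

**Proposition 5.2.** *Let $z,z'$ be regular points with $\psi^s(z)=\psi^u(z')=c$. Then $\Phi^u_{z,\alpha}=\Phi^s_{z',\alpha}$ on a strip around the line $\{\psi=c\}$, for all $\alpha<N-1$.*

*Proof.* We use induction on α, for all such pairs at once. Nearby regular points define the same sheets, so it suffices to prove equality on the line.

Assume equality for all exponents below α. By (10), the difference $\Phi^u_{z,\alpha}-\Phi^s_{z',\alpha}$ is constant on the line. Call this constant $\delta(z,z')$.

We claim that $\delta(z_1,z_2)\to0$ along any sequence of chains on this line whose gap tends to infinity, provided the points stay in compact sets of regular points modulo the lattice.

Take the two-bump orbits of Lemma 4.2. Since $\theta_1-z_1\to0$, their passage enters on the arriving sheet of $z_1$. We have $\psi^s(\theta_1)=c$ and $dL(\theta_1)=O(p)$, so the entry phase satisfies $\psi=c+O(p)$. By Lemma 5.1,

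$$\psi=c+O^*(p)\quad\text{from entry to exit}.\tag{12}$$

Hence $\psi^u(\theta_2)\to c$, and Lemma 4.1 gives $\theta_2-z_2\to0$. So the passage exits on the departing sheet of $z_2$, and both versions of (11) apply.

Subtract the two expansions and divide by $p^\alpha$. The lower terms cancel by induction. Using (12) and polynomial growth, we get $\delta(z_1,z_2)=O^*(p^{1/d})\to0$. This proves the claim.

The linear flow on $\mathbb T^2$ is recurrent. So there are regular points $z_n,z'_n$, converging to $z,z'$ modulo the lattice, with

$$\psi^s(z_n)=\psi^u(z'_n)=c,\qquad\tau(z_n)\to-\infty,\qquad\tau(z'_n)\to+\infty.$$

By the claim,

$$\delta(z,z')=\delta(z,z'_n)-\delta(z_n,z'_n)+\delta(z_n,z')\to0.\qquad∎$$

## 6. Three-bump orbits force flatness

Let $\Gamma^-=\{z^-:z\in\Gamma\}$.

**Proposition 6.1.** *For all $z\in\Gamma$ outside a discrete set, a tangent vector $Y$ to $\Gamma^-$ at $z^-$ satisfies*

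$$Y\cdot\partial_\theta\Delta(u,z^-)=O(u^{N-1}).$$

*Proof.* Require that three points be regular: $z$ itself, the point of Γ where $\psi^s=\psi^u(z)$, and the point of Γ where $\psi^u=\psi^s(z)$. By Lemma 4.1 this excludes a discrete set. Work on a short open arc of such points $z=z(t)$.

Use coordinates $\theta=\theta(t,r)$ near $z^-$ in which $g=r^q$. On the exit section define

$$K=J-p\,\Phi^s_z,\qquad K'=(J-p\,\Phi^u_z)\circ G,\qquad p'=p\circ G,\qquad J'=J\circ G.$$

The hypersurface $\Sigma=\{K=0\}$ is parametrised analytically by $(t,r,\varrho)$, where $p=\varrho^q$. On it,

$$p'=r^q+\varrho^q\gamma(t,r,\varrho),\qquad J'\in(r^q,\varrho^q),\tag{13}$$

with γ analytic. Put $n=q(N-1)$.

**Step 1: $K'$ is small at many points of Σ.** Fix $t$ and a large number $l$. Choose chains $(z_1,z(t),z_3)$ with gaps tending to infinity, and with $z_1,z_3$ in compact sets of regular points modulo the lattice.

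Let $\Theta_1$ and $\Theta_2$ be the integrals of $\lambda_0$ along the linear flow from $z_1^+$ to $z^-$, and from $z^+$ to $z_3^-$. An orbit of the linear flow returns to any transversal arc around one of its points with bounded return times. So we can arrange

$$l\le\Theta_1-\Theta_2\le l+C.$$

Take the three-bump orbits of Lemma 4.2. Their first passage enters on the arriving sheet of $z_1$ and satisfies (12), so $\theta_2\to z$. By (11) and Proposition 5.2, its exit point satisfies

$$K=O^*(p^N).\tag{14}$$

In what follows, $p,p',J',r$ are evaluated at this exit point.

By (13) and (14), $|J'|+|r|^q=O(p+|p'|)$. Lemma 5.1 applies to the second passage. Indeed, if $|p'|\ge p$, then $J'=O(p')$. Otherwise $|J'|+|p'|=O(p)$ and $T_2=O(T_1)=O(\log(1/p))$.

It follows that $p$, $p'$ and $r$ are exponentially small in the gaps. By (12), the exit phase is exponentially close to $z^-$. So the second passage follows the line through $z^+$ exponentially closely, and $\theta_3-z_3\to0$. Formula (7) now gives

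$$p'/p=e^{\Theta_1-\Theta_2}(1+o(1)).\tag{15}$$

The second passage exits on the departing sheet of $z_3$. By (11) and Proposition 5.2, $K'=O^*(p^N)$.

By (14), changing $J$ by $O^*(p^N)$ moves the exit point onto Σ. This preserves (15) and the bound on $K'$.

Put $v=r/\varrho$. By (13) and (15), after passing to a subsequence we have points of Σ with

$$(t',v,\varrho)\to(t,v_l,0),\qquad K'/p'=O^*(\varrho^n),\tag{16}$$

where $t'$ is their first coordinate and $v_l\to\infty$ as $l\to\infty$.

**Step 2: $K'$ is small on a cone in Σ.** By (13), for $v$ larger than some $v_0$, the function $K'/p'$ on Σ is analytic in $(t,v,\varrho)$ near $\varrho=0$. Write

$$K'/p'=\sum_{i\ge0}D_i(t,v)\varrho^i.$$

Each $D_i(t,\cdot)$ is a polynomial in $v$ and $(v^q+\gamma(t,0,0))^{\pm1/q}$. It is therefore meromorphic at $v=\infty$.

Suppose $i<n$ and $D_0,\dots,D_{i-1}$ vanish identically. Then (16) gives $D_i(t,v_l)=0$ for every $t$ and all large $l$. These zeros accumulate at infinity, so $D_i\equiv0$. By induction, $K'|_\Sigma$ is $\varrho^{n+q}$ times an analytic function of $(t,v,\varrho)$.

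**Step 3: a Poisson bracket is small.** Keep $v$ in a compact subinterval of $(v_0,\infty)$ with nonempty interior, and let $\varrho\to0^+$. Differentiating in $r$ costs a factor $\varrho^{-1}$, and differentiating in $p$ costs $\varrho^{-q}$. So the first derivatives of $K'|_\Sigma$ in $(t,r,p)$ are $O(\varrho^n)$.

The differentials $dK$ and $dK'$ are bounded and bounded away from zero, because $\partial_p(p\Phi)=\Phi+\varrho\,\partial_\varrho\Phi/q$ is bounded. Hence, at these points of Σ,

$$dK=\beta\,dK'+O(\varrho^n),\qquad\beta=O(1).$$

If $\mathcal R$ is dropped from (4), direct computation gives $i_Z\varpi=\partial_p(p\lambda)\,dp$. So the Hamiltonian field of $p$ on the entry section is a bounded multiple of $Z$, up to $O(\sigma^{N-1})$. The hypersurface $J=p\Phi^u_z$ is $Z$-invariant, and $G$ is symplectic. Therefore

$$\{K',p'\}=O(K')+O(p^{N-1})=O(\varrho^n).$$

It follows that $\{K,p'\}=O(\varrho^n)$ on this cone in Σ.

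But $\{K,p'\}|_\Sigma$ is analytic in $(t,r,\varrho)$ in a full neighbourhood of $r=\varrho=0$. Its homogeneous Taylor terms in $(r,\varrho)$ of degree less than $n$ vanish on an open cone, so they vanish identically. In particular,

$$\{K,p'\}\big|_{\varrho=0}=O(r^n).\tag{17}$$

**Step 4: return to Δ.** At $\varrho=0$ we have $dK=dJ-\Phi_0\,dp$, where $\Phi_0=\Phi^s_{z,0}$. By (8), the Hamiltonian field of $K$ there is

$$\mathcal Y=\partial_\varphi+\Phi_0X,\qquad X=\lambda_0^{-1}\,\nu\cdot\partial_\theta.$$

It does not vanish, and (17) says that $\mathcal Yg=O(r^n)$. Since $g=r^q$ and $n\ge q$, the field $\mathcal Y$ is tangent to $\Gamma^-$. From $\nu\cdot\partial_\theta\Phi_0=-\partial_\varphi\lambda_0$ we also get

$$[X,\mathcal Y]=\bigl(\lambda_0^{-1}\partial_\varphi\lambda_0+X\Phi_0\bigr)X=0.$$

Parametrise the arc of $\Gamma^-$ as an integral curve $\vartheta(t)$ of $\mathcal Y$, and let $X^u$ be the flow of $X$. Since the two fields commute,

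$$\partial_t\,g(X^u\vartheta(t))=(\mathcal Yg)(X^u\vartheta(t))=O(u^n).$$

On the unstable manifold $\dot\xi=\lambda_0\xi$. So the orbit starting at $(r_0e^{-u},0,0,\theta)$ has exit phase $X^u\theta$. Thus $\Delta(u,\vartheta(t))$ and $g(X^u\vartheta(t))$ are values of $p$ at two nearby times on one orbit, which is homoclinic when $u=0$.

Along that piece of orbit $\sigma=O(u)$ and $\dot p=O(\sigma^N)$. The two analytic functions of $(u,t)$ therefore differ by a multiple of $u^N$. Since $n\ge N-1$, we conclude that $\partial_t\Delta(u,\vartheta(t))=O(u^{N-1})$. ∎

### Proof of Theorem 2

Suppose $a$ is a barrier. Outside cases (E1) and (E2), Proposition 6.1 contradicts Proposition 3.3.

In case (E1) or (E2), Lemma 2.3 confines Γ to a strip parallel to $(0,1)$ or $(1,1)$, respectively. So $m$ is parallel to that vector, and $|\psi(m)|\le|m|/\kappa$.

By Lemma 4.1, the linear function ψ is monotone along $\Gamma^-$. Over one period its total variation is $2\pi|\psi(m)|$, while the length of the curve is at least $2\pi|m|$. Hence on some open arc the unit tangent $Y$ satisfies $|\psi(Y)|<2/\kappa$. As κ is large, $Y$ makes an angle less than $1/10$ with $\mathbb R\nu$. On this arc, Proposition 6.1 again contradicts Proposition 3.3.

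So $a$ is not a barrier. This proves Theorem 2, and with it Theorem 1. ∎
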